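# Finite-time collision of interfaces in the stable three-phase Muskat problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the three-phase Muskat problem in the whole plane whose two interfaces are initially separated and collide at one point in finite time. The fluids have equal viscosities and remain stably stratified. The slopes stay arbitrarily small and the $H^2$ norm stays bounded, while the curvature blows up like $(T-t)^{-1}$. The only assumption is that the two density jumps differ.

## 1. Introduction

Three immiscible fluids of equal viscosity fill a two-dimensional porous medium, with density increasing downwards. They are separated by graphs $f_1(t,x)>f_2(t,x)$, where $f_1\to c_\infty>0$ and $f_2\to0$ as $|x|\to\infty$. Let $\sigma_1,\sigma_2>0$ be the two density jumps, multiplied by a common physical constant ($\sigma_j=-\Theta_j$ in [1]). With $z_j(x)=x+if_j(x)$ and the complex velocity $w=v^1-iv^2$, the equations of [1] read

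$$
w(z)=\sum_{j=1}^2\frac{\sigma_j}{\pi i}\int_{\mathbb R}\frac{f_j'(y)}{z_j(y)-z}\,dy,\qquad \partial_tf_j=-\operatorname{Im}\big(w(z_j)z_j'\big).\tag{1.1}
$$

We take boundary values of $w$ from the middle layer.

Bierler and Matioc [1, Theorem 1.2] proved that (1.1) is locally well posed for $(f_1-c_\infty,f_2)\in H^r$, $3/2<r<2$. They also proved an alternative: *if the maximal time is finite, then either the $H^r$ norm is unbounded, or the distance between the interfaces has lower limit zero.*

Previous results on the second possibility all restrict it.

- Contact along a segment is impossible for bounded solutions, by Córdoba–Gancedo [7] and by [1].
- Gancedo and Strain [10] excluded contact at a point while $\int(\|f_1''\|_\infty+\|f_2''\|_\infty)\,dt<\infty$.
- Castro and Zou [5] obtained a lifespan independent of the gap for small analytic data with nearly constant gap.
- Wang [13] proved global decay estimates under a smallness condition that depends on the gaps.

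The known Muskat singularities are of other kinds. The interface first overturns into the unstable regime [2, 4], or one phase is a vacuum [3], or the interface touches an impermeable bottom from the start (Zlatoš [15]). Singularity formation in the stable regime on the whole plane is recorded as open in [13, 15]. The recent blow-up results [8, 14] concern smooth densities rather than interfaces.

We show that the second possibility occurs.

**Theorem 1.** *Let $\sigma_1\ne\sigma_2$, $c_\infty>0$ and $0<\varepsilon<1/3$. There are $\alpha\in(1-\varepsilon,1)$, $T<\infty$ and initial data $(f_1-c_\infty,f_2)\in C_c^\infty(\mathbb R)^2$ with $f_1>f_2$ whose solution is smooth on $[0,T)$ and has the following properties.*

1. *$|\partial_xf_j|\le\varepsilon$, and $(f_1-c_\infty,f_2)$ is bounded in $H^2\cap C^{1,\alpha}$ on $[0,T)$.*
2. *For a Lipschitz path $X(t)$,*
$$f_1(t,x)-f_2(t,x)\approx\min\big\{1,\ (T-t)^{1/(1-\alpha)}+|x-X(t)|\big\}^{1+\alpha}.$$
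*In particular, at time $T$ the interfaces touch at exactly one point.*
3. *$\|f_1''(t)\|_\infty+\|f_2''(t)\|_\infty\approx(T-t)^{-1}$.*

By [10], $C^{1,\alpha}$ cannot be replaced by $C^{1,1}$, and the exponent in (3) cannot be lowered. The data are found by a finite-dimensional shooting argument, and we make no claim of stability. The case $\sigma_1=\sigma_2$, and the stable-regime problem for a single interface, remain open.

**Mechanism and plan.** A thin layer of thickness $g$, lying along a line of slope $s$, obeys to leading order

$$
g_t=D\,(g\,Lg)_x,\qquad L=\cos\varphi\,\partial_x+\sin\varphi\,\Lambda,\qquad \tan\varphi=s\,\frac{\sigma_1-\sigma_2}{\sigma_1+\sigma_2}.\tag{1.2}
$$

Here $D>0$, $\Lambda=H\partial_x$, and $H$ is the Hilbert transform. For $\varphi=0$ this is the porous medium equation, which has a minimum principle. A tilt destroys that principle.

Section 2 constructs positive self-similar collapsing solutions of (1.2) for arbitrarily small $\varphi$. They branch off the singular steady state $x_+^{2-\varphi/\pi}$. Sections 3–5 transfer the collapse to (1.1).

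Building profiles near a singular steady state is an idea from supercritical heat equations, see [6]. Combining a compact perturbation argument with Brouwer's theorem follows, for example, [12]. The splitting into a fast and a slow mode appears in [5, 13].

**Conventions.** We write $\langle x\rangle=(1+x^2)^{1/2}$, and $a\approx b$ means $a\lesssim b\lesssim a$. By [1], (1.1) is a parabolic equation with a smooth vector field, so its solution map is smooth [11, §8.3]. Differentiating with respect to translations shows that solutions with data in $\bigcap_kH^k$ are continuous in every $H^k$ up to $t=0$, and depend continuously on the data in these spaces.

## 2. The self-similar profile

Write $\varphi=\pi\beta$ with $0<\beta<1/3$, and $\gamma=2-\beta$. Since $\|Lv\|_2=\|v'\|_2$, real functions $v,b$ satisfy

$$
\|Lv-bv\|_2^2\ge(1-\sin\varphi)\big(\|v'\|_2^2+\|bv\|_2^2\big)-2\Big|\int bvv'\Big|.\tag{2.1}
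$$

The kernel of $\Lambda$ is $-\pi^{-1}(\xi-y)^{-2}$. For functions growing like a power between $1$ and $2$, we replace $(\xi-y)^{-2}$ by $(\xi-y)^{-2}-\mathbf 1_S(y)y^{-2}$. Different admissible sets $S$ change $L$ by a constant. We write $L_+$ for $S=(1,\infty)$ and $L_-$ for $S=(-\infty,-1)$.

On $\xi>0$,

$$
L\xi_+^e=\mu(e)\xi^{e-1},\qquad \mu(e)=e\,\frac{\sin(\pi e+\varphi)}{\sin\pi e}.\tag{2.2}
$$

This holds for $|\operatorname{Re}e|<1$, and modulo constants for $1<\operatorname{Re}e<2$. In the first strip, the sign of the kernel gives $\operatorname{Re}\mu(e)\ge\mu(\operatorname{Re}e)$. The latter is positive for $-\beta<\operatorname{Re}e<1-\beta$.

**Proposition 2.** *Let $N\ge7$ be odd and $\beta_N=2/N$. There are $(\beta,q)$ arbitrarily close to $(\beta_N,3-\beta_N)$, a smooth function $G$ and a primitive $M$ of $G$ such that*

$$
LG+qM/G-\xi=\text{const},\qquad G\approx\langle\xi\rangle^{q-1},\qquad |G^{(j)}|\lesssim_j\langle\xi\rangle^{q-1-j}.
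$$

### 2.1. A linear problem on the half-line

For $(\beta,\delta)$ near $(\beta_N,0)$ put

$$q=3-\beta+\delta,\qquad G_0=\xi_+^\gamma\langle\xi\rangle^\delta,\qquad M_0=\int_0^\xi G_0,\qquad a=qM_0/G_0^2 .$$

Define $LG_0$ using $S=(0,\infty)$. On $\xi>0$, the residual

$$R_\delta=LG_0+\frac{qM_0}{G_0}-\xi=LG_0+\frac{\delta}{G_0}\int_0^\xi G_0\langle y\rangle^{-2}dy$$

vanishes for $\delta=0$. Let $E=\partial_\delta R_\delta|_{\delta=0}$. For $k$ supported in $[0,\infty)$, the linearized operator is

$$\mathcal Tk=L_+k-a\,z[k],\qquad z[k]=k-G_0K/M_0,\qquad K=\int_0^\xi k .$$

We use the norms $\|v\|_{b_0,b_1}^2=\int_0^\infty v^2\xi^{-2b_0}\langle\xi\rangle^{2b_0-2b_1}\,d\xi/\xi$ and the exponents

$$e_0=-\beta_N/2,\qquad e_1=2-7\beta_N/4,\qquad e_2=e_1+2-q .$$

Define Hilbert spaces by $\|f\|_{\mathsf Y}=\|f\|_{e_0-1,e_2}$ and $\|k\|_{\mathsf X}^2=\|k\|^2_{e_0,e_1}+\|k'\|^2_{\mathsf Y}$. All the spaces $\mathsf X$ embed in the fixed space $\mathsf X_\flat$ obtained by replacing $e_2$ with $1-2\beta_N/3$.

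**Lemma 3.** *For $(\beta,\delta)$ near $(\beta_N,0)$, the map*

$$(k,c,d,\lambda)\mapsto\mathcal Tk-c+dE+\lambda\,\xi^{1-\beta}\log\xi$$

*is an isomorphism from $\{k\in\mathsf X:\int_1^2k=0\}\times\mathbb R^3$ onto $\mathsf Y$, with uniformly bounded inverse. For $\delta=0$, the $\lambda$-component $\lambda_0(\beta)$ of the preimage of $1/\xi$ changes sign at $\beta_N$.*

*Proof. Step 1: estimates and index.* For $0\le t\le1$ let

$$\mathcal T_tk=tL_+k+(1-t)(k'+k/\xi)-az[k].$$

Its first-order part is a positive multiple of an operator $L$ with angle in $[0,\varphi]$.

Let $\psi_j$ be a dyadic partition of unity. The commutator $[L,\psi_j]$ has norm $O(2^{-j})$ on $L^2$. Interactions of non-adjacent dyadic intervals are bounded by Hardy's inequality, because $-1<e_0<1<e_2+1<2$. Hence the $L^2(\mathbb R)$ norms of $L(\psi_jk)-\psi_jL_+k$, square-summed with the weights of $\mathsf Y$, are $O(\|k\|_{e_0,e_2+1})$. The same holds for $(\psi_j(k-z))'$. In particular $\mathcal T_t:\mathsf X\to\mathsf Y$ is bounded.

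Apply (2.1) to $v=\psi_jz$, use $|a'|\lesssim a/\xi$, and sum. This controls $\|k'\|_{\mathsf Y}+\|az\|_{\mathsf Y}$. Since $k=z-G_0\int_\xi^\infty z/M_0$, Hardy's inequality gives

$$\|k\|_{\mathsf X}\lesssim\|\mathcal T_tk\|_{\mathsf Y}+\|k\|_{e_0,e_2+1}.\tag{2.3}$$

The Mellin symbol $t\mu(e)+(1-t)(e+1)$ has real part bounded below by a positive constant on $\operatorname{Re}e=e_0$. Apply the Mellin–Plancherel theorem to $k$ cut off to $(0,2)$. Since $a\approx\xi^{\beta-1}$ there, (2.3) improves to

$$\|k\|_{\mathsf X}\lesssim\|\mathcal T_tk\|_{\mathsf Y}+\|k\|_{e_0-\beta_N/2,\ e_1+\beta_N/2}.\tag{2.4}$$

The last norm is compact on $\mathsf X_\flat$, so every $\mathcal T_t$ is semi-Fredholm. Testing with $K\in C_c^\infty(0,\infty)$ shows that any element of the cokernel of $\mathcal T_0$ solves a second-order linear ODE. Thus $\operatorname{ind}\mathcal T=\operatorname{ind}\mathcal T_0\ge-2$, and the map in the lemma has index at least $0$.

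*Step 2: injectivity at $(\beta_N,0)$.* For $\delta=0$, direct computation gives, modulo constants,

$$
\mathcal T\xi^e=\mu(e)\xi^{e-1}+\frac{\gamma-e}{e+1}\,\xi^{e-1+\beta},\qquad E=\mathcal T\Big(\xi^\gamma\log\frac{\langle\xi\rangle}{\xi}\Big)+\mu'(\gamma)\xi^{1-\beta},\tag{2.5}
$$

with $\mu'(\gamma)\neq0$. For $e=j\beta$ with $0\le j\le N-2$, the functions $\xi^e$ and $\xi^e\log\xi$ lie in $\mathsf X$. For these $e$, both coefficients in the first formula are finite and nonzero, because $N$ is odd.

Subtracting a combination of these functions converts a right side $(A+B\log\xi)\xi^{1-\beta}$ into $(A'+B'\log\xi)/\xi$, and $(A,B)\mapsto(A',B')$ is invertible. It therefore suffices to prove the following.

*Claim. If $k\in\mathsf X$ and $\mathcal Tk=f:=c+(A+B\log\xi)/\xi$, then $A=B=0$ and $k\in\mathbb R\,\xi^{1-\beta}$.*

Let $\mathsf D=\xi\partial_\xi$. Apply (2.3) to difference quotients under dilation. This gives $\mathsf Dk\in\mathsf X$, with $\mathcal T\mathsf Dk=(\mathsf D+1)f+\beta az[k]+\text{const}$. By induction, $\mathsf D^mk\in\mathsf X$ for all $m$.

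Write $K\in\mathcal S(b_0,b_1)$ if every $\mathsf D^mK$ is $O(\xi^{b_0})$ at $0$ and $O(\xi^{b_1})$ at $\infty$. Then $K\in\mathcal S(1+e_0,1+e_1)$ and

$$(\mathsf D-q)K=\mathcal BK-c\,\xi^\gamma-F,\qquad \mathcal BK=\xi^\gamma LK',\quad F=(A+B\log\xi)\xi^{1-\beta}.$$

For $b_0,b_1\in(0,2)$, the operator $\mathcal B$ maps $\mathcal S(b_0,b_1)$ to $\mathcal S(b_0-\beta,b_1-\beta)$. The same holds for $b_1\in(2,3)$ with $L_+$ in place of $L$.

Integrating the equation repeatedly from infinity lowers $b_1$ to $\gamma$. We may then use the unsubtracted $L$. We remove the constant $c$ by subtracting a multiple of $\xi^\gamma$ from $K$, since $\mathcal B\xi^\gamma=0$. Continuing, we reach

$$K\in\mathcal S(1-\beta/2,\ 1-3\beta/4).\tag{2.6}$$

Put $q_j=q-j\beta$, so that $q_N=1-\beta$. Define $K_0=K$ and $K_{j+1}=(\mathsf D-q_j)K_j$. From $(\mathsf D-p+\beta)\mathcal B=\mathcal B(\mathsf D-p)$ we get

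$$V:=\mathcal BK_N=K_{N+1}+\prod_{j=1}^N(\mathsf D-q_j)F=K_{N+1}+\tilde B\,\xi^{1-\beta},$$

where $\tilde B$ is $B$ times a nonzero constant. Since $\mathcal B\xi^{1-\beta}=0$, we have $(\mathsf D-q_{N+1})V=\mathcal BV$.

Consequently $V_j=\mathcal B^jV$ satisfies $(\mathsf D-q_{N+1+j})V_j=\mathcal BV_j$. It lies in $\mathcal S(1-\beta,q_{N+j})$ as long as $q_{N+j}>0$. Because $\beta<1/3$, we can choose $j$ with $0<q_{N+j}<(1-\beta)/2$. Multiply the equation by $\xi^{-\gamma}V_j$ and integrate by parts. The boundary terms vanish and $H$ is antisymmetric, so

$$\Big(\frac{1-\beta}2-q_{N+1+j}\Big)\int_0^\infty\xi^{-\gamma}V_j^2=-\cos\varphi\int_0^\infty (V_j')^2 .$$

Thus $V_j=0$. Then $V_{j-1}$ is a multiple of $\xi^{q_{N+j}}$ and is $O(\xi^{1-\beta})$ at $0$, so it vanishes too. Descending, $V=0$.

Now $K_{N+1}=-\tilde B\xi^{1-\beta}$, and (2.6) forces $B=0$. So $K$ is a combination of pure powers, and (2.6) forces $K=0$. Hence $A=0$, which proves the claim.

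*Step 3: conclusion.* Injectivity at $(\beta_N,0)$, the uniform estimate (2.4) and weak compactness give a uniform lower bound for the map at nearby parameters. The index bound then gives surjectivity.

For $\delta=0$, (2.5) shows that, modulo $\mathcal T\mathsf X+\mathbb R$,

$$\xi^{-1}\equiv C(\beta)\xi^{(N-1)\beta-1}=C(\beta)\big[\xi^{1-\beta}+(N\beta-2)\xi^{1-\beta}\log\xi+O_{\mathsf Y}((N\beta-2)^2)\big],$$

with $C$ continuous and nonzero. The term $\xi^{1-\beta}$ does not contribute to $\lambda$, by the formula for $E$. So $\lambda_0=C(\beta)(N\beta-2)+O((N\beta-2)^2)$. ∎

### 2.2. Splitting the nonlinear equation

Let $\epsilon>0$ be small and $J=\epsilon^{3-2\beta}$. Let $\chi$ be a fixed smooth step function of $\xi/\epsilon$, equal to $0$ for $\xi\le\epsilon$ and to $1$ for $\xi\ge2\epsilon$. We seek $G=G_0+\chi k+h$ such that, with $M=\int_0^\xi G$,

$$LG_0+L_+(\chi k)+L_-h+(qM-J)/G-\xi=c.\tag{2.7}$$

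Write $h^\flat=h\mathbf 1_{\xi<-1}$. Equation (2.7) follows from $\lambda=0$ and the two equations

$$\mathcal Tk-c+\delta E+\lambda\xi^{1-\beta}\log\xi=-\mathcal R\qquad(\xi>0),\tag{O}$$

$$L_-h-\chi L_-h^\flat=J/G-(1-\chi)(LG_0+qM/G-\xi-c)-[L_+,\chi]k\qquad(\xi\in\mathbb R),\tag{I}$$

where

$$\mathcal R=\mathbf 1_{\xi>\epsilon}\big(LG_0+L_-h^\flat+qM/G-\xi+az[k]-\delta E\big).$$

Let $p=(\epsilon^2+\xi^2)^{(1-\beta)/2}\langle\xi\rangle^\delta$. We work in the range

$$|\delta|+|c|+\|k\|_{\mathsf X_\flat}\le Q\epsilon^2,\tag{2.8}$$

$$h\approx\epsilon^2(\epsilon+\xi)^{-\beta}\quad(\xi\ge0),\qquad h\approx\frac{J\langle\xi\rangle^q}{p+|\xi|}\quad(\xi\le0).\tag{2.9}$$

Below, $o(\cdot)$ refers to $\epsilon\to0$ with $Q$ fixed.

**The remainder in (O).** Sobolev's inequality gives $|k|\lesssim Q\epsilon^2\xi^{e_0}$ for $\xi\le1$ and $|k|\lesssim Q\epsilon^2G_0$ for $\xi\ge1$. So $|\chi k|\le G_0/2$, and $|1-G_0/G|\lesssim_Q\epsilon^2(1+\xi^{-2})$ for $\xi>\epsilon$. On that set,

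$$\mathcal R=-\frac{G_0}Gaz[h]+\Big(1-\frac{G_0}G\Big)az[k]+\frac{G_0}Gaz[(1-\chi)k]+(R_\delta-\delta E)+L_-h^\flat .$$

The last four terms have $\mathsf Y$-norms $O_Q(\epsilon^{2+\beta})$, $O_Q(\epsilon^{2+\beta})$, $O(\delta^2)$ and $O(J)$. Also $|az[h]|\lesssim\epsilon^2\xi^{-1}\langle\xi\rangle^{|\delta|}$. Therefore

$$\mathcal R=-\mathbf 1_{\xi>\epsilon}\frac{G_0}Gaz[h]+o_{\mathsf Y}(\epsilon^2),\qquad\|\mathcal R\|_{\mathsf Y}\le C\epsilon^2,\tag{2.10}$$

where $C$ is independent of $Q$ once $\epsilon$ is small.

**The form of (I).** Kernel estimates give

$$|L_+(\chi k)|\lesssim Q\epsilon^2\big((\epsilon+|\xi|)^{e_0-1}+\langle\xi\rangle^{e_1-1}\big)\quad(\xi\le0),\qquad |[L_+,\chi]k|\lesssim Q\epsilon^{1+e_0}\langle\xi/\epsilon\rangle^{-2}\quad(\xi\ge0).$$

The second bound uses the local $C^{1/2}$ bound on $k$. With $\mathcal J[h]=J+q\int_\xi^0h$, equation (I) becomes

$$
\begin{aligned}
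L_-h+|\xi|+LG_0-\mathcal J[h]/h&=o(p)&&(\xi\le0),\\
L(h-h^\flat)-J/G&=o\big(\epsilon^{1-\beta}\langle\xi/\epsilon\rangle^{-2}\big)&&(\xi\ge0).
\end{aligned}\tag{2.11}
$$

**Lemma 4.** *There are smooth functions $h_-\le h_+$, continuous in $(\beta,\delta)$, which satisfy (2.9) and*

$$
\begin{aligned}
\pm\big(L_-h_\pm+|\xi|+LG_0-\mathcal J[h_\pm]/h_\pm\big)&\gtrsim p&&(\xi\le0),\\
\pm\big(L(h_\pm-h_\pm^\flat)-J/(2^{\mp1}G_0+h_\pm)\big)&\gtrsim\epsilon^{1-\beta}\langle\xi/\epsilon\rangle^{-2}&&(\xi\ge0).
\end{aligned}
$$

*The constants are independent of $\epsilon$ and $Q$.*

*Proof.* For $\xi\le0$,

$$LG_0=\frac{\sin\varphi}\pi\int_0^\infty G_0(y)\big(y^{-2}-(y+|\xi|)^{-2}\big)dy .$$

So $0\le LG_0\lesssim p$ there, and $LG_0\ge c_0p$ for $\xi\le-\epsilon$.

*Left pieces.* For $A>0$ let $V_A=Ap-\xi$. Let $B_A$ be the function $JV_A^{-1}\exp(q\int_\xi^0V_A^{-1})$, multiplied by a cutoff equal to $1$ for $\xi\le0$ and to $0$ for $\xi\ge\epsilon$. On $\xi\le0$ it satisfies (2.9) and $\mathcal J[B_A]=V_AB_A$. Each derivative costs a factor $(\epsilon+|\xi|)^{-1}$. Hence

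$$|L_-B_A|\lesssim\epsilon^{1-\beta}+J\langle\xi\rangle^{q-2}\quad(\xi\le0),\qquad|L(B_A-B_A^\flat)|\lesssim A^{-1}\epsilon^{1-\beta}\langle\xi/\epsilon\rangle^{\beta-2}\quad(\xi\ge0),$$

uniformly for $A\ge c_0/4$. Moreover $L(B_A-B_A^\flat)\le0$ for $\xi\ge\epsilon$.

*Right pieces.* The symbol of $L$ factors as $(i\omega)^{1-\beta}(-i\omega)^\beta$. Therefore

$$\Phi(x)=\int_{-\infty}^x(x-y)^{-\beta}W(y)\,dy\quad\text{satisfies}\quad L\Phi(x)=-\int_x^\infty(y-x)^{-\beta}W'(y)\,dy .$$

Take a smooth $W_+\ge0$ supported in $[-2,\infty)$, with $W_+'<0$ on $[-1,\infty)$ and $W_+=x^{\beta-3/2}$ for large $x$. Then $\Phi_+\approx\langle x\rangle^{-\beta}$ and $L\Phi_+\approx\langle x\rangle^{-3/2}$ on $x\ge-1$.

Take a nonzero $W_-\ge0$ in $C_c^\infty(-1,0)$. Then $\Phi_-\approx\langle x\rangle^{-\beta}$ and $L\Phi_-=0$ on $x\ge0$. Both $L\Phi_\pm$ are bounded on $\mathbb R$. Set

$$h_+=c_1(R\epsilon)^\gamma\,\Phi_+\big(\xi/(R\epsilon)\big)+B_{c_0/4},\qquad h_-=A^{-1}\epsilon^\gamma\,\Phi_-(\xi/\epsilon)+B_A .$$

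*The upper barrier.* For $\xi\le-R\epsilon$ we have $\mathcal J[h_+]/h_+\le|\xi|+c_0p/4+o(p)$. If $c_1$ is small and $R$ is large, also $|L_-h_+|\le c_0p/4$ there. This gives the inequality in that region.

For $\xi\ge-R\epsilon$, the $\Phi_+$ term contributes at least a constant times $c_1(R\epsilon)^{1-\beta}\langle\xi/(R\epsilon)\rangle^{-3/2}$. The unfavourable terms are $O(\epsilon^{1-\beta})$ for $\xi\le0$ and $O(\epsilon^{1-\beta}\langle\xi/\epsilon\rangle^{-3/2})$ for $\xi\ge0$, uniformly in large $R$. So a large $R$ works.

*The lower barrier.* On $\xi\le0$ we have $\mathcal J[h_-]/h_--|\xi|\gtrsim Ap$, while $L_-h_-+LG_0\lesssim p$.

On $[0,\epsilon]$ we have $L(h_--h_-^\flat)\lesssim A^{-1}\epsilon^{1-\beta}$, and beyond $\epsilon$ this quantity is nonpositive. Finally $J/(2G_0+h_-)\gtrsim\epsilon^{1-\beta}\langle\xi/\epsilon\rangle^{-2}$. A large $A$ gives the inequalities, and also $h_-\le h_+$. ∎

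### 2.3. Proof of Proposition 2

**A fixed point.** Fix a short closed interval $I$ around $\beta_N$ at whose endpoints $\lambda_0$ has opposite signs. Let

$$L_1h=\cos\varphi\,h'+\frac{\sin\varphi}\pi\,\mathrm{p.v.}\!\int_{|\xi-y|<1/2}\frac{h(\xi)-h(y)}{(\xi-y)^2}\,dy .$$

Write (I) as $L_1h=\mathcal F(h)$, where $\mathcal F$ involves no singular integral of $h$. The operator $-L_1$ generates a Lévy process with bounded jumps, and $(1+L_1)^{-1}$ has a square-integrable symbol. So $(1+L_1)^{-1}$ is convolution with a probability density having all moments.

Consider tuples $(\beta,\delta,c,k,h)$ with $\beta\in I$, with (2.8), and with $h$ continuous and $\sup\langle\xi\rangle^{-3}|h|<\infty$. Put $\tilde h=\min(\max(h,h_-),h_+)$, and evaluate $\mathcal R$ and $\mathcal F$ at $\tilde h$. Define a new tuple as follows.

- $(k,c,\delta,\lambda)^{\rm new}$ is the preimage of $-\mathcal R$ in Lemma 3.
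- $h^{\rm new}=(1+L_1)^{-1}(\tilde h+\mathcal F(\tilde h))$.
- $\beta^{\rm new}$ is the point of $I$ nearest to $\beta+\varsigma\lambda^{\rm new}$. The sign $\varsigma=\pm1$ is chosen so that $\varsigma\lambda_0>0$ at the right endpoint of $I$.

By (2.10), condition (2.8) is preserved for a fixed large $Q$ and small $\epsilon$. The functions $h^{\rm new}$ are locally equicontinuous and $O_\epsilon(\langle\xi\rangle^2)$. Give $k$ the weak topology. Then the image is relatively compact. The map is continuous, by dominated convergence and the uniqueness in Lemma 3. The Schauder–Tychonoff theorem gives a fixed point.

**The truncation of $h$ is inactive.** At a point where $h>h_+$ we have $\tilde h=h_+$, while $\tilde h\le h_+$ everywhere. The off-diagonal kernel of $L$ is negative, and $\mathcal J$ is monotone. The subtraction in $L_-$ spoils this comparison only by $O(J\langle\xi\rangle^{q-2})=o(p)$ on $\xi\le0$.

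Thus (2.11) and Lemma 4 give $(1+L_1)(h-h_+)\le0$ on $\{h>h_+\}$. The maximum principle gives $h\le h_+$. To apply it, subtract a small multiple of the supersolution $\cosh\kappa\xi$, with $\kappa$ small, and mollify. In the same way $h\ge h_-$. So (I) and (O) hold.

**The defect $\lambda$ vanishes for small $\epsilon$.** Suppose not. Then, along a sequence $\epsilon\to0$, $\beta$ is a fixed endpoint of $I$ and $\lambda\lambda_0(\beta)>0$.

By (2.9), a subsequence of $\epsilon^{-2}(h-h^\flat)$ converges weakly to some $h_0\approx\xi_+^{-\beta}$. By (2.11), $Lh_0=0$ on $\xi>0$. The only zero of $\mu$ on $\operatorname{Re}e=-\beta$ is $e=-\beta$. So the bounded function $\xi^\beta h_0$ has Fourier transform in $\log\xi$ supported at the origin. Hence $h_0=b\xi^{-\beta}$ with $b>0$.

By (2.10), $\epsilon^{-2}\mathcal R$ converges weakly to $2b/((1-\beta)\xi)$. Passing to the limit in (O) gives $\epsilon^{-2}\lambda\to-2b\lambda_0(\beta)/(1-\beta)$, a contradiction.

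Fix such an $\epsilon$ and replace $M$ by $M-J/q$. By (2.7)–(2.9), $G$ solves the profile equation and $G\approx\langle\xi\rangle^{q-1}$.

**Derivative bounds.** Since $L$ is elliptic, $G$ is smooth. For large $R$ put

$$u(x)=R^{1-q}G(Rx),\qquad u_1(x)=qR^{-q}M(Rx)/x,\qquad\theta=R^{q-3}.$$

On a fixed annulus, $u\approx u_1\approx1$ and $\theta Lu=x(u-u_1)/u$, up to a constant of size $O(\theta)$. Let $\psi$ be a cutoff to the annulus, $v=\psi(u-u_1)$ and $b=x/u$. If $u$ is bounded in $H^m$ near $\operatorname{supp}\psi$, then $u_1$ is bounded in $H^{m+1}$, and

$$\|\theta Lv-bv\|_{H^m}\lesssim\theta.\tag{2.12}$$

Take $m=0$. The primitive $\int_0^yxt\,(u_1(x)+t)^{-1}dt$ and its $x$-derivative are $O(y^2)$ at $y=u-u_1$. Integration by parts therefore gives $|\int bvv'|\lesssim\|v\|_2$. By (2.1), $\theta^2\|v'\|_2^2+\|v\|_2^2\lesssim\theta^2+\theta\|v\|_2$. So $u$ is bounded in $H^1_{\rm loc}$.

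Now every $\tilde v$ supported in the annulus satisfies $|\int b\tilde v\tilde v'|\lesssim\|\tilde v\|_2^{3/2}\|\tilde v'\|_2^{1/2}$. For small $\theta$, (2.1) then gives $\theta\|\tilde v'\|_2+\|\tilde v\|_2\lesssim\|\theta L\tilde v-b\tilde v\|_2$. Apply this to $\partial^mv$, absorb $[\partial^m,b]v$ by interpolation, and use (2.12). This bounds $u$ in $H^{m+1}_{\rm loc}$, uniformly in $R$. Induction finishes the proof. ∎

## 3. Linearization at the profile

From Section 2 we retain only $L,\varphi,G,M,q$; other letters are reused. We take $N$ large, so that $\alpha:=q-2\in(1-\varepsilon,1)$. Put $\eta=(1-\alpha)/6$.

Fix an even $\psi_0\ge0$ in $C_c^\infty(-1,1)$ with integral $1$, and let $\mathbb Lv=Lv-\int\psi_0Lv$. Since $M/G\to\pm\infty$ at $\pm\infty$, we can translate $G$ so that $\int\psi_0M/G=0$. Then

$$G\,(\xi-\mathbb LG)=qM.\tag{3.1}$$

Define

$$\mathcal An=G\,\mathbb Ln'-(\xi-\mathbb LG)n'+qn,\qquad\|n\|=\|\langle\xi\rangle^{-q-\eta-1/2}n\|_2,$$

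and let $\mathcal H$ be the corresponding Hilbert space.

**Lemma 5.** *$\mathcal A$ generates a strongly continuous semigroup on $\mathcal H$, with $C_c^\infty$ in its domain. There are $\nu\in(0,\eta/2)$, $\nu'>\nu$ and a finite-rank spectral projection $P$ such that $\|e^{\tau\mathcal A}(1-P)\|\lesssim e^{-\nu'\tau}$. Moreover $((\mathcal A+\nu)y,y)\gtrsim|y|^2$ for a suitable inner product on $\operatorname{ran}P$.*

*Proof.* Put $\Omega=\langle\xi\rangle^{q+\eta+1/2}G^{-1/2}\approx\langle\xi\rangle^p$, where $p=q/2+\eta+1\in(3/2,5/2)$. Let $u=n/\Omega$. We claim that

$$\big\|\langle\xi\rangle\big(\Omega^{-1}\mathbb L(\Omega u)'-Lu'\big)\big\|_2\lesssim\|u'\|_2+\|u/\langle\xi\rangle\|_2 .$$

Decompose the input and output into dyadic pieces of sizes $R$ and $R'$. For $R\approx R'$ this is the usual commutator estimate. For separated scales, the kernel of $L\partial$ is $O(|\xi-y|^{-3})$, and the subtracted average has kernel $O(\langle y\rangle^{-3})$. For $R\gg R'$ these two cancel up to $O(R'/R^4)$. The operator norms are thus $O((R'/R)^{5/2-p})$ for $R\gg R'$ and $O((R/R')^{p-3/2})$ for $R\ll R'$. These bounds are summable, which proves the claim.

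Next, $\int uLu'=-\cos\varphi\|u'\|_2^2$, and $\mathbb LG$ is a symbol of order $\alpha$. Integrating the transport term by parts gives

$$(\mathcal An,n)_{\mathcal H}\le-\tfrac12\cos\varphi\,\|u'\|_2^2-\eta\|n\|^2+C\|\langle\xi\rangle^{(\alpha-1)/2}n\|^2 .$$

By cutting off, this holds on the domain $\{n\in\mathcal H:u'\in L^2,\ \mathcal An\in\mathcal H\}$. Lions' form of the Lax–Milgram theorem, with test space $C_c^\infty$, shows that $\lambda-\mathcal A$ is onto for large $\lambda$. The Lumer–Phillips theorem gives the semigroup.

Since $\alpha<1$, the last term is compact relative to the first two. Hence, for a finite-rank $\mathcal K$, the semigroup of $\mathcal A-\mathcal K$ decays like $e^{-\eta\tau/2}$. By Duhamel's formula it differs from $e^{\tau\mathcal A}$ by a compact operator.

By [9, Theorem V.3.1], for each $\nu<\eta/2$ the spectrum in $\operatorname{Re}\lambda\ge-\nu$ consists of finitely many eigenvalues of finite multiplicity. On the complementary subspace, the semigroup decays at an exponential rate greater than $\nu$. Choose $\nu>0$ with no eigenvalue on $\operatorname{Re}\lambda=-\nu$. ∎

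## 4. Estimates for the Muskat system

### 4.1. Setup

For $\omega\in\mathbb C$ let $[\omega]=\operatorname{Re}\omega-(\operatorname{Im}\omega)H$. This is the real operator with symbol $\omega$ at positive frequencies. For a slope $s$ and real functions $\kappa_1,\kappa_2$, put $e=1+is$, $\Sigma=\sigma_1e+\sigma_2\bar e$, and

$$Y=\sigma_2\kappa_2-\sigma_1\kappa_1+iH(\sigma_1\kappa_1+\sigma_2\kappa_2),\qquad Z=\operatorname{Im}(Y/e)=|e|^{-2}H\big([\sigma_1e]\kappa_1+[\sigma_2\bar e]\kappa_2\big).$$

Let $T_1(s)=[\sigma_2\bar e/\Sigma]$ and $T_2(s)=-[\sigma_1e/\Sigma]$, so that $T_1-T_2=1$. Computing symbols gives

$$\kappa_j=T_j(\kappa_1-\kappa_2)+T_3Z,\qquad\operatorname{Re}(Y/e^2)=-\Big[\frac{2\sigma_1\sigma_2}{|e|^2\Sigma}\Big](\kappa_1-\kappa_2)+T_4Z,\tag{4.1}$$

where $T_3,T_4$ are operators of the same type, smooth in $s$.

Because $\sigma_1\ne\sigma_2$, there is a slope $s_*$ with $\arg\Sigma=\varphi$, and $s_*\to0$ as $N\to\infty$. At $s_*$ the bracket in (4.1) equals $D(\cos\varphi+\sin\varphi\,H)$ with $D>0$.

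Let $\dot\ell=-D\ell^\alpha$ and $\ell(0)=\ell_0$, so that $\ell^{1-\alpha}=D(1-\alpha)(T-t)$. Put

$$\tau=-\log\ell,\qquad m_*=\ell^qM(x/\ell),\qquad g_*=m_*' .$$

By (3.1), $\partial_tm_*=Dg_*\mathbb L_\ell g_*$. Here $\mathbb L_\ell$ is $\mathbb L$ with the average taken at scale $\ell$.

**Data.** Let $\chi$ be a cutoff equal to $1$ on $[-2,2]$ and supported in $(-3,3)$. Fix a linear right inverse $\iota:\operatorname{ran}P\to C_c^\infty$ of $P$. The parameters are a slope $s_0$ with $|s_0-s_*|\le\ell_0^\eta$, and a function $n_0\in\operatorname{ran}\iota$ of size $O(\ell_0^\nu)$. Define $F_j$ by

$$F_j''=T_j(s_0)(G+n_0')'',\qquad F_2(0)=F_2'(0)=0,\qquad F_1-F_2=G+n_0' .$$

For a small $r_0$ set

$$f_j(0,x)=\chi(x)s_0x+\chi(x/r_0)\,\ell_0^{1+\alpha}F_j(x/\ell_0)+\delta_{1j}\big(1-\chi(x/r_0)\big)r_0^{1+\alpha}.$$

Here $c_\infty=r_0^{1+\alpha}$. Any other value is obtained by dilating $(t,x,f_j)$, which preserves (1.1) and the slopes.

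**Moving frame.** Let $g=f_1-f_2$ and $\zeta_\lambda=x+i(f_2+\lambda g)$ for $0\le\lambda\le1$. Thus $z_j=\zeta_{\lambda_j}$ with $\lambda_1=1$, $\lambda_2=0$. Let $\bar u=\int_0^1\operatorname{Re}w(\zeta_\lambda)\,d\lambda$.

From now on $x$ is measured from the point $X(t)$ defined by $X(0)=0$ and $\dot X=\int\psi_0(\xi)\bar u(t,\ell\xi)\,d\xi$. Then

$$\partial_tf_j'=-\operatorname{Im}\big(w'(z_j)z_j'^2\big)-(\operatorname{Re}w(z_j)-\dot X)f_j'',\qquad\partial_tg+\big((\bar u-\dot X)g\big)'=0.\tag{4.2}$$

For arbitrary constants $c_j$,

$$w'(z)=\sum_j\frac{\sigma_j}{\pi i}\int\Big(\frac{f_j'}{z_j'}-c_j\Big)\frac{z_j'\,dy}{(z_j-z)^2}=\sum_j\frac{\sigma_j}{\pi i}\int\frac{f_j''\,dy}{z_j'^2(z_j-z)}.\tag{4.3}$$

Let $m$ be the primitive of $g$ with $\partial_tm=-(\bar u-\dot X)g$ and with $m=m_*+\ell_0^qn_0(x/\ell_0)$ near $x=0$ at $t=0$. Define $n$, $\tilde g$ and $s$ by

$$\chi(x)(m-m_*)=\ell^qn(\tau,x/\ell),\qquad\tilde g=\big(\chi(m-m_*)\big)',\qquad s(t)=f_2'(t,0).$$

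Initially $n=n_0+n_{\rm far}$. The function $n_{\rm far}$ is independent of the parameters, and $\|n_{\rm far}\|\lesssim\ell_0^\eta$.

**Bootstrap assumptions.** Put $\rho=\ell+|x|$ and $r=\min(\rho,1)$. On an initial time interval we assume

$$|f_j|\le1,\quad|f_j'|\le\varepsilon_0,\quad|f_j''|+r|f_j'''|\le Ar^{\alpha-1},\quad A^{-1}\le\frac g{\min(\rho,r_0)^{1+\alpha}}\le A,\tag{B1}$$

$$\|n\|\le\ell^\nu,\qquad|s-s_*|\le\ell^\eta,\qquad|\dot s|\le\ell^{\alpha-1+2\eta}.\tag{B2}$$

The constants are chosen in the following order.

1. $\varepsilon_0\le\varepsilon$ is small, depending on $\sigma_1,\sigma_2$.
2. The profile is chosen with $|s_*|\ll\varepsilon_0$.
3. $A$ is so large that the last two conditions in (B1) hold with $A/2$ for the data. They must also hold with $A/2$ for $T_j(s_*)g_*''$ and $g_*$ on $\rho\le r_0$. This choice is independent of $r_0$ and of $\ell_0\ll r_0$.
4. $r_0$ is small. In particular the data satisfy $|f_j|\le1/2$ and $|f_j'|\le\varepsilon_0/2$.
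5. $\ell_0$ is small.

Implicit constants never depend on $\ell_0$, on the parameters, or on the time interval.

### 4.2. Regularity uniform in the thickness

**Lemma 6.** *Under (B1), $|w|\lesssim1$ in the middle layer, $\|(f_1-c_\infty,f_2)\|_{H^2}\lesssim1$, and*

$$|\partial_x^kf_j|+|\partial_x^{k-1}w(\zeta_\lambda)|\lesssim r^{1+\alpha-k}\qquad(2\le k\le100).$$

*Proof. Step 1: the velocity.* A local Cauchy integral of a Hölder density over a Lipschitz graph is bounded. To see this, subtract the value of the density at $x=\operatorname{Re}z$ and use $|z_j(y)-z|\ge|y-x|$. By (B1), $f_j'$ is bounded in $C^\alpha$. For $|y-x|\ge1$ the kernel in (1.1) is $(y-x)^{-1}+O(|y-x|^{-2})$, and we integrate by parts. Thus $|w|\lesssim1$.

In the first formula of (4.3), take $c_j=(f_j'/z_j')(x)$ and split the density smoothly at distance $r/2$ from $x$. Integrate the near part by parts. This gives $|w'|\le C_Ar^{\alpha-1}$, with $C_A$ independent of $r_0$. We can therefore fix $r_0$ so that

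$$|w(\zeta_\lambda)-w(\zeta_0)|\le AC_A\min(\rho,r_0)^{2\alpha}\le\varepsilon_0.\tag{4.4}$$

It also follows that $|\operatorname{Re}w(\zeta_\lambda)-\dot X|\lesssim r^\alpha$. Interpolation in (B1) gives $|g'|\lesssim r^\alpha$.

*Step 2: the flat system.* For $d>0$, with $P_\pm$ the projections to positive and negative frequencies, let

$$\mathcal C_\lambda v=2\sigma_2e^{-\lambda d\Lambda}P_+v_2-2\sigma_1e^{-(1-\lambda)d\Lambda}P_-v_1 .$$

Suppose that on $[-t_1,0]$

$$\partial_t\phi_j+\operatorname{Im}\mathcal C_{\lambda_j}\phi'=N_j,\qquad N_1-N_2=d(\Psi'+\tilde\Psi).$$

We claim that, with $C$ depending only on $\sigma_1,\sigma_2$,

$$\|\phi(0)\|_{C^{3/2}}\le C\sup_t\big(\|N\|_{C^{1/2}}+\|\Psi\|_{C^{1/2}}+\|\tilde\Psi\|_\infty+\|\phi\|_\infty\big)+C\|\phi(-t_1)\|_{C^{3/2}}.\tag{4.5}$$

If $t_1=1/d$ and $d\le d_0$, the last term can be replaced by $C(d_0)\|\phi(-t_1)\|_\infty$.

The symbol of the system is

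$$|\omega|\begin{pmatrix}\sigma_1&\sigma_2\mathfrak q\\ \sigma_1\mathfrak q&\sigma_2\end{pmatrix},\qquad\mathfrak q=e^{-d|\omega|}.$$

The matrix has distinct eigenvalues, of sizes $1$ and $1-\mathfrak q$. Its eigenprojections are smooth in $\mathfrak q\in[0,1]$. At $\mathfrak q=1$ the slow projection annihilates $(1,1)$. So the slow part of $N$ is a combination of $(1-\mathfrak q)N$ and $N_1-N_2$.

Consider the dyadic block $|\omega|\approx R\ge1$, and let $\mathfrak m=\min(1,dR)$. Applying $\omega\partial_\omega$ preserves the size bounds on the eigenvalues. Hence the fast and slow propagators have $L^1$ kernels of size $e^{-cRt}$ and $e^{-cR\mathfrak mt}$. Duhamel's formula bounds the forced part of the block by

$$CR^{-1}\|N_R\|_\infty+C\mathbf 1_{dR\le1}(dR^2)^{-1}\|(N_1-N_2)_R\|_\infty .$$

This proves (4.5). For $t_1=1/d$, the initial block is damped by $e^{-cR\min(1,1/d_0)}$, which gives the variant.

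*Step 3: windows.* Fix $(t_0,x_0)$, and write $r=r(t_0,x_0)$ and $\mathfrak a=r^\alpha$. Follow the particle on the lower interface through this point. Take it as the origin, and rescale lengths and time by $\vartheta r$, with $\vartheta$ small. The rescaled thickness at the origin is $d\approx\mathfrak a/\vartheta$.

The *window* is $|x|\le4$, $-1/d\le t\le0$, cut off at the initial time. Its physical duration is $O(\vartheta^2r^{1-\alpha})$. By Step 1, the weight $r$ varies on the window by a factor at most $2$ when $\vartheta$ is small.

Put $U_\lambda=w(\zeta_\lambda)-w(\zeta_0(0))$. Up to a function of $t$ in the first equation,

$$\partial_tf_j=-\operatorname{Im}(U_{\lambda_j}z_j'),\qquad\partial_tg=-\Big(g\int_0^1\operatorname{Re}U_\lambda\,d\lambda\Big)'.\tag{4.6}$$

On the window, $f_j''=O(\vartheta\mathfrak a)$, $U_\lambda=O(\mathfrak a)$, $U_\lambda'=O(\vartheta\mathfrak a)$, and $g/d=1+O(\vartheta)$ in $C^1_x$. Using (4.4), we fix $\vartheta$ so that $z_j'-1$, $g/d-1$ and $U_\lambda$ are at most $2\varepsilon_0$ in $C^1_x$.

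We compare the Cauchy kernel with the flat one. Put $\mathfrak d=i(\lambda-\lambda_j)d$ and $o(x)=g(x)/(dz_j'(x))-1$. Taylor's formula gives

$$\frac{z_j'(y)}{z_j(y)-\zeta_\lambda(x)}=\sum_{l\ge0}\frac{o(x)^l\,\mathfrak d^l}{(y-x-\mathfrak d)^{l+1}}+R(x,y),\qquad|R|+|x-y||\partial_xR|\lesssim1.\tag{4.7}$$

The term $l=0$ produces $\mathcal C_\lambda$. For $l\ge1$, the kernel $\mathfrak d^l(y-\mathfrak d)^{-l-1}$ has $L^1$ norm at most $\pi$. So these terms sum to an operator of norm $C\varepsilon_0$ on $C^{1/2}$. The kernel $R$, and the commutator of $\mathcal C_\lambda$ with a cutoff, map compactly supported bounded functions to $C^{1/2}$. All these bounds are uniform in $d$ and $\lambda$.

*Step 4: induction.* We prove $\|\partial^kf_j\|_{C^{1/2}}+\|\partial^{k-1}U_\lambda\|_{C^{1/2}}\lesssim\mathfrak a$ on all windows. For $k=2$ this follows from (B1), (4.3) and (4.7).

Let $k\ge3$. On a compact time interval, let $\mathcal M$ be the supremum over windows of $\mathfrak a^{-1}\|\partial^kf(0)\|_{C^{1/2}(-1,1)}$. It is finite, and it controls the corresponding norm on each whole window up to an absolute factor. Call a quantity *small* if it is at most

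$$\mathfrak a\big(C\varepsilon_0\mathcal M+C'(1+\mathcal M)^\theta\big),$$

where $\theta<1$ and $C$ depends only on $\sigma_1,\sigma_2$. By the induction hypothesis and interpolation, $\|\partial^kf\|_\infty$ is small.

Let $\psi=1$ on $[-1,1]$, with support in $(-2,2)$. Let $\tilde\psi=1$ on $[-3,3]$, with support in $(-4,4)$. Set $\phi_j=\psi\,\partial^{k-1}f_j$.

Split the first density in (4.3) using $\tilde\psi$. The far part and its derivatives are $O(\mathfrak a)$ on $|x|\le2$. In the near part of $w^{(k-1)}$, integrate by parts $k-1$ times. The resulting density against $dz_j/(z_j-z)$ is $\tilde\psi\,\partial^kf_j/(z_j')^{k+1}+O_{C^{1/2}}(\mathfrak a)$. By (4.7),

$$\|\psi\,\partial^{k-1}U_\lambda-\mathcal C_\lambda\phi'\|_{C^{1/2}(\mathbb R)}\ \text{ is small}.\tag{4.8}$$

Differentiating the first equation of (4.6) shows that $\phi$ solves the flat system with $\|N\|_{C^{1/2}}$ small. The Cauchy–Riemann equations give

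$$\operatorname{Im}(\mathcal C_1-\mathcal C_0)\phi'=d\,\partial_x\int_0^1\operatorname{Re}\mathcal C_\lambda\phi'\,d\lambda .$$

Put $W=d^{-1}\partial^{k-1}\big(g\int_0^1\operatorname{Re}U_\lambda\,d\lambda\big)$. The second equation of (4.6) gives $N_1-N_2=d(\Psi'+\tilde\Psi)$ with

$$\Psi=\int_0^1\operatorname{Re}\mathcal C_\lambda\phi'\,d\lambda-\psi W,\qquad\tilde\Psi=\psi'W .$$

Here $\|\Psi\|_{C^{1/2}}$ is small, by (4.8) and because $\partial^lg/d=O(1)$ in $C^{1/2}$ for $l\le k-1$. The norm $\|\tilde\Psi\|_\infty$ is small by interpolation.

Now apply (4.5), using the bounds on the data for windows that reach the initial time. We get $\mathcal M\le C\varepsilon_0\mathcal M+C'(1+\mathcal M)^\theta$. For $C\varepsilon_0\le1/2$ this bounds $\mathcal M$, and (4.8) then bounds $\partial^{k-1}U_\lambda$.

*Step 5: the $H^2$ bound.* On $|x|\le1$, $f_j''$ is bounded in $L^2$ because $\alpha>1/2$. On $|x|\ge1/2$, the gap is bounded below and the derivatives of $f_j$ are bounded. There we differentiate (4.2) and (4.3) and expand the kernels at the diagonal:

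$$\partial_tf_j''+\frac{\sigma_j}{1+f_j'^2}\Lambda f_j''+V_j\,\partial_xf_j''=\mathcal K_j(f_1'',f_2'').$$

The coefficient $V_j$ is bounded in $C^1$. The operator $\mathcal K_j$ is a sum of bounded multiples of the identity, bounded multiples of a truncated Hilbert transform, and kernels of size $O(\langle x-y\rangle^{-2})$. So it is bounded on $L^2$.

Multiply by $f_j''$ times the square of a cutoff that equals $1$ on $|x|\ge1$. The commutator of $\Lambda$ with a Lipschitz function is bounded on $L^2$, so Gronwall's inequality bounds $\|f_j''\|_2$. The same expansion in (1.1) gives $\|\partial_tf_j\|_2\lesssim1+\|f_1'\|_2+\|f_2'\|_2$, which bounds the $L^2$ norm. ∎

### 4.3. The thin-layer limit

Write $u=\mathcal O(b)$ if $|\partial_x^ju|\lesssim\rho^{b-j}$ on $\mathbb R$ for $j$ up to a fixed order. For $-1<b<0$, the operator $H$ preserves $\mathcal O(b)$ with the loss of one derivative. We lose derivatives only in this way and by interpolation against Lemma 6, and at least ten always remain.

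Let $Y$ and $Z$ be formed from $\kappa_j=\chi f_j''$ and $s=s(t)$.

**Lemma 7.** *Under (B1) and (B2),*

$$\chi\,w'(\zeta_\lambda)=e^{-3}Y+\mathcal O(\alpha-1+3\eta),\qquad Z=\mathcal O(\alpha-1+2\eta),\qquad|\dot s|\lesssim\ell^{\alpha-1+3\eta}.$$

*Proof.* Both $\chi w'(\zeta_\lambda)$ and $Y$ are $\mathcal O(\alpha-1)$. Since $3\eta=(1-\alpha)/2$, the first assertion follows by interpolation if the difference is $O(1)$ for small $\rho$.

Use the second formula in (4.3) with $z=\zeta_\lambda(x)$. Note that $|z_j'(y)-e|\lesssim\rho(y)^\alpha$. The contribution of $(1-\chi)f_j''$ is $O(1)$, by integration by parts.

For $|y-x|\ge\rho/2$, the kernel $z_j'^{-2}(z_j-z)^{-1}$ differs from $e^{-3}(y-x)^{-1}$ by $O(|y-x|^{\alpha-1})$. Against $\kappa_j=O(\rho^{\alpha-1})$ this contributes $O(1)$, since $\alpha>1/2$.

On $I=\{|y-x|\le\rho/2\}$, subtract from the density $f_j''/z_j'^3$ its value at $x$. We have

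$$\int_I\frac{dz_j}{z_j-z}=(-1)^j\pi i+O(\rho^\alpha),\qquad|y-x|\,\Big|\frac{z_j'}{z_j-z}-\frac1{y-x}\Big|\lesssim\rho^\alpha+\frac{g(x)}{g(x)+|y-x|}.$$

The error is therefore $O(\rho^{2\alpha-1}|\log\rho|)=O(1)$. The main terms add up to $e^{-3}Y$.

Put $b=\alpha-1+3\eta$. By (4.2) and the first assertion,

$$\chi\,\partial_tf_j'=-Z+\mathcal O(b).\tag{4.9}$$

Differentiate in $x$ and apply the linear map that defines $Z$:

$$\partial_tZ+|e|^{-2}\big((\sigma_1+\sigma_2)\Lambda+s(\sigma_1-\sigma_2)\partial_x\big)Z=\partial_x\mathcal O(b)+(1+|\dot s|)\,\mathcal O(\alpha-1).$$

By (B2), $|\dot s|\lesssim(T-t)^{-2/3}$. Also $Z(0)=\mathcal O(b)$. Indeed, the pair $T_j(s_0)v$ has $Z=0$ for every $v$, and $\kappa_j(0)$ differs from such a pair only on $|x|\ge r_0$.

The propagator over a time lapse $u$ is convolution with a Poisson kernel $\Pi$ of width $\approx u$, shifted by $O(u)$. For $-1<b'<0$,

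$$|\Pi*\mathcal O(b')|\lesssim(\rho+u)^{b'},\qquad|\Pi'*\mathcal O(b')|\lesssim(\rho+u)^{b'-1}.$$

Since $\rho$ decreases in time, Duhamel's formula gives

$$|Z|\lesssim\rho^b+\int_0^T\big((\rho+u)^{b-1}+u^{-2/3}(\rho+u)^{\alpha-1}\big)du\lesssim\rho^b,$$

where we used $\alpha>2/3$. Interpolation gives $Z=\mathcal O(\alpha-1+2\eta)$. Evaluating (4.9) at $x=0$ bounds $\dot s$. ∎

**Lemma 8.** *Under (B1) and (B2), $\partial_\tau n=\mathcal An+\mathcal N$ with $\|\mathcal N\|\lesssim\ell^{3\nu/2}$. If $\ell_0$ is small, all inequalities in (B1) hold with a strict margin.*

*Proof.* We have $\bar u'=\int_0^1\operatorname{Re}(w'(\zeta_\lambda)\zeta_\lambda')\,d\lambda$. The function $\chi g''-g_*''-\tilde g''$ is $\mathcal O(\alpha-1)$ and vanishes on $|x|\le2$, so it is $\mathcal O(\alpha-1+\eta)$. Lemma 7, (4.1) and $|s-s_*|\le\ell^\eta$ therefore give, after integration,

$$\bar u-\dot X=-D\,\mathbb L_\ell(g_*+\tilde g)+O(\rho^{\alpha+\eta})\qquad(|x|\le1).$$

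It follows that

$$\partial_t\big(\chi(m-m_*)\big)=D\big(g_*\mathbb L_\ell\tilde g+\tilde g\,\mathbb L_\ell g_*+\tilde g\,\mathbb L_\ell\tilde g\big)+O(\rho^{1+2\alpha+\eta}).$$

This also holds for $|x|\ge1$, where every term is $O(\rho^{1+2\alpha})$. In the variables $(\tau,\xi)$ it says that $\mathcal N=n'\mathbb Ln'+O(\ell^\eta\langle\xi\rangle^{1+2\alpha+\eta})$.

Interpolate on dyadic intervals between $\|n\|\le\ell^\nu$ and Lemma 6:

$$|\partial_\xi^jn|\lesssim\langle\xi\rangle^{q-j}\big(\ell^\nu\langle\xi\rangle^\eta\big)^{3/4}\qquad(1\le j\le20).\tag{4.10}$$

Thus $|n'\mathbb Ln'|\lesssim\ell^{3\nu/2}\langle\xi\rangle^{1+2\alpha+3\eta/2}$. Since $1+2\alpha+3\eta/2<q+\eta$ and $3\nu/2<\eta$, the bound on $\mathcal N$ follows.

Next we claim that, for some $c\in(0,\eta)$,

$$|\tilde g|\lesssim\rho^{1+\alpha+c}.\tag{4.11}$$

We may assume $|x|\le1$. Put $c_1=\nu/(2\eta)$. If $\ell\ge|x|^{1+c_1}$, then $\ell^\nu(\rho/\ell)^\eta\lesssim\rho^{\nu/2}$, and (4.10) gives the claim. It also holds at $t=0$, by the choice of data.

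Otherwise, let $t'$ be the first time with $\ell\le|x|^{1+c_1}$. The claim holds at $t'$. After $t'$ we have $\rho\approx|x|$ and $|\partial_t\tilde g|\lesssim|x|^{2\alpha}$. The remaining time is $O(|x|^{(1+c_1)(1-\alpha)})$. Integrating in time proves (4.11).

By interpolation, (4.1) and Lemma 7, after decreasing $c$,

$$\kappa_j=T_j(s_*)g_*''+\mathcal O(\alpha-1+c).$$

On $|x|\le1$ we also have $g=g_*(1+O(\rho^c))$ and $f_j'=s+O(\rho^\alpha)$. These bounds improve the last three conditions in (B1) on $\rho\le r_1$, for some $r_1\le r_0$ independent of $\ell_0$.

On $\rho\ge r_1$, the time derivatives of $f_j,\dots,f_j'''$ are bounded by Lemma 6, and $\partial_tf_j$ is bounded everywhere. Since $T\to0$ as $\ell_0\to0$, the margins of the initial data persist in all remaining cases. ∎

## 5. Proof of Theorem 1

For a small constant $\kappa>0$, put

$$\mathbf y=\kappa^{-1}\big(\ell^{-\nu}Pn,\ \ell^{-\eta}(s-s_*)\big)\in\operatorname{ran}P\times\mathbb R .$$

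For $\mathbf y_0=(y_0,y_0')$ in the closed unit ball, choose

$$n_0=\iota(\kappa\ell_0^\nu y_0-Pn_{\rm far}),\qquad s_0=s_*+\kappa\ell_0^\eta y_0' .$$

Then $\mathbf y=\mathbf y_0$ at $t=0$. For small $\kappa$ and $\ell_0$, (B1) and (B2) hold strictly at $t=0$. For $\dot s$ this follows from (4.9) and the bound on $Z(0)$, neither of which uses (B2).

Suppose that (B1), (B2) and $|\mathbf y|\le1$ hold on an initial interval. Lemmas 5 and 8 and Duhamel's formula give

$$\|n\|\le\big(C\kappa+O(\ell_0^{\nu/2})\big)\ell^\nu,$$

where $C$ depends only on the semigroup, $P$ and $\iota$. Fix $\kappa<1/2$ with $C\kappa<1/4$. For small $\ell_0$, this bound and Lemmas 7 and 8 improve every inequality in (B1) and (B2).

The $H^2$ norm is bounded, and the gap is at least a constant times $\ell^{1+\alpha}$. By the continuation criterion of [1], the solution therefore exists and satisfies (B1) and (B2) as long as $t<T$ and $|\mathbf y|\le1$.

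Lemma 5, Lemma 8 and $|\partial_\tau s|\lesssim\ell^{2\eta}$ give

$$\partial_\tau|\mathbf y|^2\ge c|\mathbf y|^2-O(\ell_0^{\nu/2}).$$

So $\mathbf y$ can meet the unit sphere only by crossing it strictly outwards.

Suppose every $\mathbf y_0$ reached the sphere before time $T$. Then the exit point would depend continuously on $\mathbf y_0$, and would equal $\mathbf y_0$ on the sphere. This would be a retraction of the ball onto its boundary, contradicting Brouwer's theorem. Hence some solution satisfies (B1) and (B2) on all of $[0,T)$.

For this solution, assertions (1) and (2) follow from (B1), Lemma 6 and $\ell\approx(T-t)^{1/(1-\alpha)}$. The upper bound in (3) is (B1), since $\ell^{\alpha-1}\approx(T-t)^{-1}$. Finally, by (4.10),

$$\ell^{-1-\alpha}g(t,\ell\xi)\to G(\xi)\quad\text{in }C^2_{\rm loc}\quad\text{as }t\to T .$$

Since $G''\not\equiv0$, this gives the lower bound in (3). ∎
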